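\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate,1]{label=\roman*),ref=\roman*)}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\D}{\,\mathrm d}

\begin{document}
\title{Pure-jump symbiotic branching in dimensions two and higher}
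\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the diffusive scaling limit of the infinite rate symbiotic branching model on $\Z^d$ for every $d\ge2$ and every correlation $\varrho\in(0,1)$, for initial states of finite mass and finite mutual energy. If $\varrho\le\cos(2\pi/(d+2))$, the limit is the heat flow. Otherwise it is a self-dual Markov process with stable jumps of infinite variation, which we characterize by an explicit martingale problem. Continuum symbiotic branching therefore exists in every dimension. Earlier constructions concern the line, and the plane with $\varrho=0$.

The proof combines tightness with self-duality, and treats the limiting semigroup in the generalized Feller setting in which Cox, Karbach and Khedher [\emph{Stochastic Process. Appl.} \textbf{151} (2022)] constructed affine processes on a cone of operators. The bounds that it needs come from an exact identity for the jump intensity. This identity also yields the mean intensity and the one-point distributions of the limit.
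\end{abstract}
\maketitle

\section{Introduction}

The subject of this article is the continuum limit of \emph{symbiotic branching} in dimensions $d\ge2$. In this model two populations $u$ and $v$ migrate, and each one branches at a rate proportional to the local size of the other. On $\Z^d$ it reads
\begin{equation}\label{eq:sbm}
\begin{aligned}
\mathrm du_t(k)&=\cA u_t(k)\D t+\sqrt{\gamma u_t(k)v_t(k)}\D W^1_t(k),\\
\mathrm dv_t(k)&=\cA v_t(k)\D t+\sqrt{\gamma u_t(k)v_t(k)}\D W^2_t(k).
\end{aligned}
\end{equation}
Here $\cA f(k)=\frac12\sum_{l\sim k}(f(l)-f(k))$, and the $(W^1(k),W^2(k))$ are independent pairs of Brownian motions with correlation $\varrho$. As $\gamma\to\infty$ one obtains the \emph{infinite rate} model, a jump process in which every site holds at most one type.

On the line, \eqref{eq:sbm} has a continuum analogue driven by space-time white noise. For $d\ge2$ that equation has no classical meaning, and it is a basic question for which $d$ and $\varrho$ there is a random continuum model at all. We answer it for the scaling limit of the infinite rate model with positive correlation. Put
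\[
\theta=\arccos(-\varrho),\qquad p=\pi/\theta .
\]
A short version of the result follows. The full statement is Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:intro}
Let $d\ge2$ and $\varrho\in(0,1)$. Rescale the infinite rate model on $\Z^d$ diffusively, and assume that the initial states converge and have bounded mass and mutual energy. Then the processes converge in law in the Skorokhod topology.
\begin{enumerate}
\item If $\varrho\le\cos\frac{2\pi}{d+2}$, the limit is the heat flow.
\item If $\varrho>\cos\frac{2\pi}{d+2}$, the limit is the solution, unique in law, of
\begin{equation}\label{eq:spde}
\partial_tu=\tfrac12\Delta u+\dot M^1,\qquad \partial_tv=\tfrac12\Delta v+\dot M^2,\qquad uv=0 .
\end{equation}
Here $M^1$ and $M^2$ are compensated sums of atoms $r\delta_\xi$ and never jump together. For both of them the jumps have compensator $\frac p\pi r^{-1-p}\D r\,L(\mathrm dt,\mathrm d\xi)$, and the random measure $L$ is part of the solution.
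\end{enumerate}
\end{theorem}

The intensity $L$ is not prescribed in \eqref{eq:spde}. It is determined by the constraint $uv=0$, and Proposition~\ref{prop:explicit} identifies it as a collision local time of $u$ and $v$. Case ii) covers all $\varrho>0$ in the plane, all $\varrho>(\sqrt5-1)/4$ for $d=3$, and all $\varrho>1/2$ for $d=4$.

The model with $\varrho=0$, known as mutually catalytic branching, was introduced on $\Z^d$ and on $\R$ by Dawson and Perkins \cite{DP98}. Its uniqueness rests on the self-duality of Mytnik \cite{Myt98}. Etheridge and Fleischmann \cite{EF04} extended the model and the duality to other $\varrho$, and $p$ was identified as the critical moment exponent in \cite{BDE11}. The infinite rate model on the lattice is due to Klenke and Mytnik \cite{KM12} for $\varrho=0$ and to D\"oring and Mytnik \cite{DM12} in general.

\emph{On the line}, an infinite rate continuum model for $\varrho\in(-1,0)$ was constructed in \cite{BHO16}; see \cite{HOV18} for $\varrho=-1$ and \cite{BO20} for a survey. The work closest to ours is that of Hammer and Ortgiese \cite{HO15}. They show, for $d=1$ and $\varrho<0$, that the rescaled lattice model converges to this process in the Meyer--Zheng topology, and they propose to look for an explicit description by rescaling the lattice jump equations. A jump equation on the line for a variant with one immobile type is derived in \cite{KM20}. \emph{In the plane}, a continuum model was constructed in \cite{DEF02,DFM03} for $\varrho=0$ and small $\gamma$. We know of no earlier construction for $d=2$ and $0<|\varrho|<1$, or for $d\ge3$ and any $|\varrho|<1$.

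The arguments in \cite{BHO16,HO15,DEF02} use moments of order at least two. The main obstacle for $\varrho>0$ is that the jumps have tails of index $p<2$, so that such moments are infinite. Moreover, the limit creates atoms, and the condition $uv=0$ is not preserved by weak convergence.

For the generalized Feller property we follow Cox, Karbach and Khedher \cite{CKK22}, who construct affine jump processes of infinite variation by means of the generalized Feller theory of \cite{DT10,CT20}. They give the state space a weak topology and a weight with compact sublevel sets. They then prove a growth bound that is uniform over a family of simpler jump processes, and compare generators on exponential functions along the dual flow. In our case the weight is the sum of mass and mutual energy, the simpler processes are the lattice models, and a second, random, solution takes the place of their Riccati flow. The new ingredient is identity \eqref{eq:key}, which expresses a potential of $L$ through the positive harmonic function of a wedge. It replaces the missing second moments, and the threshold for $\varrho$ can be read off from it.

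\subsection{Layout of the article}
Section~\ref{sec:main} formulates one martingale problem for the lattice and the continuum and states the main result. Section~\ref{sec:analysis} contains the identity for the jump intensity and the bounds that follow from it. In Section~\ref{sec:existence} we construct the limiting semigroup and prove the main result. Section~\ref{sec:outlook} lists the cases that we leave open, and Appendix~\ref{app} collects heat kernel estimates.

\subsection{Notation}
Let $Q=[0,\infty)^2$. For $z\in\R^2$ put $|z|=|z_1|+|z_2|$ and $\Pi(z)=z_1z_2$. We write $\cM$ for the Radon measures on $\R^d$ with the vague topology, $\langle\cdot,\cdot\rangle$ for integration, and $m(x)=u(\R^d)+v(\R^d)$ for $x=(u,v)\in\cM^2$. Functions are identified with the measures of which they are densities. The set of pairs of nonnegative functions in $C_c^\infty(\R^d)$ is denoted by $\cT$.

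For $\eps\in(0,1]$ let $\lambda_\eps$ be $\eps^d$ times counting measure on $G_\eps=\eps\Z^d$. Let $\cA_\eps f(\xi)=\frac1{2\eps^2}\sum_e(f(\xi+\eps e)-f(\xi))$, where $e$ runs over the $2d$ unit vectors of $\Z^d$. For $\eps=0$ let $\lambda_0$ be Lebesgue measure on $G_0=\R^d$ and $\cA_0=\frac12\Delta$. The semigroup of $\cA_\eps$ is $S^\eps_t$, and its kernel with respect to $\lambda_\eps$ is $g^\eps_t$. For a measure $x$ we set $S_t^\eps x(\xi)=\langle x,g^\eps_t(\xi-\cdot)\rangle$.

Constants $c,C\in(0,\infty)$ depend only on $d$ and $\varrho$ unless we say otherwise, and $f\asymp g$ means $cg\le f\le Cg$.

\subsection{Setting}
Throughout, $d\ge2$ and $\varrho\in(0,1)$, so that $p\in(1,2)$. Put
\[
\kappa=1-\tfrac d2(p-1).
\]
Then $\kappa>0$ if and only if $p<1+2/d$, that is, if and only if $\varrho>\cos\frac{2\pi}{d+2}$.

The linear map $z\mapsto\hat z=e^{-i\theta/2}z_1+e^{i\theta/2}z_2$ takes $Q$ onto the wedge $\{|\arg|\le\theta/2\}$. Hence $w(z)=i\hat z^{\,p}$ maps $Q$ homeomorphically onto the closed upper half-plane, and $w(z)=z_1^p-z_2^p$ on $\partial Q$. We call a function on $Q$ \emph{harmonic} if it is continuous and, as a function of $\hat z$, harmonic in the open wedge. The basic example is
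\begin{equation}\label{eq:H}
H(z)=\operatorname{Im}w(z)=|\hat z|^p\cos(p\arg\hat z)\asymp\Pi(z)|z|^{p-2}.
\end{equation}
The last expression is nondecreasing in each coordinate. Since $\Pi(z)\le|z|^2$,
\begin{equation}\label{eq:HPi}
H\le C\,\Pi^{p/2}\qquad\text{and}\qquad H(z)\le C\,\Pi(z)^{p-1}|z|^{2-p}\qquad\text{on }Q .
\end{equation}

\section{Symbiotic branching on $\R^d$ and statement of main result}\label{sec:main}

For $a\in\partial Q$ let $\nu_a$ be the image of the measure $\pi^{-1}(\omega-w(a))^{-2}\D\omega$ on $\R$ under the map $\omega\mapsto w^{-1}(\omega)-a\in\R^2$. In particular, $\nu_0$ equals $\frac p\pi r^{-1-p}\D r$ on each of the two positive half-axes.

\begin{definition}\label{def:system}
Let $\eps\in[0,1]$. On a filtered probability space satisfying the usual conditions, let $X=(u,v)$ be an adapted c\`adl\`ag $\cM^2$-valued process that is carried by $G_\eps$ and has locally bounded mass. Let $L$ be a random measure on $(0,\infty)\times G_\eps$ such that $t\mapsto L((0,t]\times B)$ is finite, adapted and continuous for all Borel sets $B$. Put
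\[
a=a(t,\xi)=X_{t-}(\{\xi\})\ \text{ if }\eps>0,\qquad a=0\ \text{ if }\eps=0,
\]
and assume that $a$ takes values in $\partial Q$. We call $(X,L)$ an \emph{$\eps$-system} from $x=X_0$ if the following hold.
\begin{enumerate}
\item Every jump of $X$ has the form $j\delta_\xi$ with $j\in\R^2$, and the jump measure $N(\mathrm dt,\mathrm d\xi,\mathrm dj)$ has compensator $\nu_a(\mathrm dj)L(\mathrm dt,\mathrm d\xi)$.
\item With $\tilde N$ the compensated jump measure, we have for all $\varphi\in C_c^\infty(\R^d)$
\[
\langle X_t,\varphi\rangle=\langle x,\varphi\rangle+\int_0^t\langle X_s,\cA_\eps\varphi\rangle\D s+\int_0^t\!\!\iint\varphi(\xi)\,j\,\tilde N(\mathrm ds,\mathrm d\xi,\mathrm dj).
\]
\end{enumerate}
The system is \emph{separated} if, almost surely, $u_t$ and $v_t$ are mutually singular for almost every $t$. We write $L_t=L((0,t]\times G_\eps)$.
\end{definition}

By a solution of \eqref{eq:spde} we mean a separated $0$-system. For $\eps>0$ every $\eps$-system is separated.

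We use the following description of the lattice model; see \cite[Theorem 4.4 and Proposition 4.14]{DM12}, which extend \cite[Theorem 1.3]{KM12}. A linear time change adapts it to our normalization of $\cA$. Start the infinite rate model from a summable state in $(\partial Q)^{\Z^d}$. Then it is a c\`adl\`ag $(\partial Q)^{\Z^d}$-valued process, and each coordinate is the sum of the drift given by $\cA$ and of its compensated jumps. Different sites do not jump together. A site $k$ in state $a$ jumps to $a+j$ at rate $\ell_t(k)\nu_a(\mathrm dj)$, where
\[
\ell_t(k)=p\sin\theta\,\big(u_t(k)^{p-1}\cA v_t(k)+v_t(k)^{p-1}\cA u_t(k)\big).
\]
The total mass is a nonnegative supermartingale, so $\sum_k\ell_t(k)$ is locally bounded. By the scaling relation in Lemma~\ref{lem:nu} below, the \emph{rescaled lattice model}
\begin{equation}\label{eq:rescaled}
X^\eps_t=\eps^d\sum_{k}(u,v)_{t/\eps^2}(k)\,\delta_{\eps k},\qquad L^\eps(\mathrm dt,\cdot)=\eps^{dp-2}\sum_k\ell_{t/\eps^2}(k)\,\delta_{\eps k}\D t
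\end{equation}
is an $\eps$-system. This is all that we need to know about it.

For $x\in\cM^2$ carried by $G_\eps$ define the \emph{mutual energy} and the \emph{weight}
\[
\cE_\eps(x)=\int_0^\infty e^{-r}\int\Pi(S^\eps_rx)\D\lambda_\eps\D r,\qquad V_\eps(x)=1+m(x)+\cE_\eps(x).
\]
If the $\lambda_\eps$-densities of $x$ are bounded by $K$, then $\cE_\eps(x)\le Km(x)$. We write $V=V_0$, and take as state space
\[
E=\{x\in\cM^2:V(x)<\infty\}
\]
with the vague topology. Energy conditions of this kind go back to \cite{DEF02}.

For $z,y\in\R^2$ let $[z,y]=z_1\hat y+z_2\overline{\hat y}$. This form is symmetric, and $\operatorname{Re}[z,y]=\cos(\theta/2)|z||y|$ for $z,y\in Q$. For a pair $x=(u,v)$ of finite measures and a bounded $Q$-valued function $y$ put
\[
[x,y]=\langle u,\hat y\rangle+\langle v,\overline{\hat y}\rangle,\qquad F_y(x)=F(x,y)=e^{-[x,y]} .
\]
Up to a constant factor in the exponent this is the duality function of \cite{Myt98,EF04}. Generalized Feller semigroups and the space $\cB_V(E)$ are recalled in Section~\ref{ssec:feller}.

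\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\varrho\in(0,1)$.
\begin{enumerate}
\item Let $\kappa>0$. For every $x\in E$ there is a separated $0$-system $(X,L)$ from $x$, and its law is unique. The process $X$ is strong Markov. Its transition semigroup $(P_t)_{t\ge0}$ is a generalized Feller semigroup on $\cB_V(E)$ with $\|P_t\|\le e^t$, and
\begin{equation}\label{eq:selfdual}
P_tF_y(x)=P_tF_x(y),\qquad x,y\in\cT,\ t\ge0 .
\end{equation}
\item Let $\kappa\le0$. Every $0$-system from $x\in E$ has $L=0$ and $X_t=S^0_tx$. It is not separated unless one component of $x$ vanishes.
\item Let $\eps_n\downarrow0$, and let $X^{\eps_n}$ be rescaled lattice models from states $x_n$ with $x_n\to x$ vaguely and $\sup_nV_{\eps_n}(x_n)<\infty$. Then $x\in E$, and $X^{\eps_n}$ converges in law in the Skorokhod space $D([0,\infty),\cM^2)$ to the process in i) or ii), respectively.
\end{enumerate}
\end{theorem}

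\begin{proof}[Outline of the proof]
The function $H$ of the smoothed state decreases in mean at a rate that is given exactly by $L$ (Proposition~\ref{prop:key}). The function $\Pi$ of the smoothed state is a supermartingale. These two facts give bounds on the weight and on $L$ that are uniform in $\eps$ (Proposition~\ref{prop:bounds}). It follows that limit points exist and are $0$-systems (Proposition~\ref{prop:tight}). For $\kappa>0$ we then run an arbitrary separated system against one fixed solution. This approximates its expectations of exponentials by continuous functions of the initial state, uniformly on sublevel sets of the weight (Proposition~\ref{prop:compare}). Uniqueness and the generalized Feller property follow together. The details are in Section~\ref{ssec:proof}.
\end{proof}

\begin{remark}[Comparison with superprocesses]
The condition $p<1+2/d$ is also the one under which super-Brownian motion with $p$-stable branching has densities \cite{Fle88}, and under which the heat equation with $p$-stable noise is solved in \cite{Myt02}. Stable processes are known to be embedded in planar Brownian motion at times defined by cones \cite{LG87,DMS21}. This makes their appearance here plausible, but we do not use these results.
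\end{remark}

\section{Analysis of the jump intensity}\label{sec:analysis}

\subsection{The jump measures}

\begin{lemma}\label{lem:nu}
Let $a\in\partial Q$ and $r>0$. The image of $\nu_a$ under $j\mapsto rj$ is $r^p\nu_{ra}$. Moreover, $j_1j_2\le0$ holds $\nu_a$-almost everywhere, and
\begin{equation}\label{eq:tail}
\nu_a(|j|>r)\le Cr^{-p},\qquad\int j_1j_2\,\nu_a(\mathrm dj)=-\frac{|a|^{2-p}}{p\sin\theta}.
\end{equation}
Finally, $\nu_a\to\nu_0$ vaguely on $\R^2\setminus\{0\}$ as $a\to0$.
\end{lemma}

\begin{proof}
The scaling relation follows from $w(rz)=r^pw(z)$. The sign of $j_1j_2$, the convergence and the case $a=0$ are clear from the definition. By scaling and symmetry it remains to check \eqref{eq:tail} for $a=(1,0)$. The tail is then at most $C/r\le Cr^{-p}$ for $r\le1$, and at most $Cr^{-p}$ for $r\ge1$. The integral equals $-\pi^{-1}\int_0^\infty s^{1/p}(1+s)^{-2}\D s=-1/(p\sin\theta)$.
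\end{proof}

For $z\in a+Q$ and a function $f$ on $Q$ that has a $C^2$ extension near $z$, put
\[
\cJ_af(z)=\int\big(f(z+j)-f(z)-\nabla f(z)\cdot j\big)\,\nu_a(\mathrm dj).
\]
The function $H$ has such an extension near every $z\ne0$.

\begin{lemma}\label{lem:harmonic}
Let $a\in\partial Q$ and $z\in a+Q$. If $z\neq0$, then $\cJ_aH(z)=-1$. If $f$ is bounded and harmonic and has a $C^2$ extension near $z$, then $\cJ_af(z)=0$.
\end{lemma}

\begin{proof}
Write $z=a+b$, let $f$ be $H$ or bounded, and put
\[
R(z')=f(b+z')-f(z)-\nabla f(z)\cdot(z'-a),\qquad z'\in Q .
\]
Then $R(z')=O(|z'-a|^2)$ near $a$. On $\partial Q$ the function $R$ grows at most linearly, by \eqref{eq:H}. So $R(a+\cdot)$ is $\nu_a$-integrable by \eqref{eq:tail}, and its integral is $\cJ_af(z)$.

By Herglotz's theorem, a nonnegative harmonic function $h$ on the upper half-plane that is continuous up to $\R$ is the Poisson integral of its boundary values plus $c_h\operatorname{Im}w$, where $c_h=\lim_{s\to\infty}h(is)/s$. Regard $H(b+z')$, $z_1'$ and $z'_2$ as functions of $w=w(z')$. They are nonnegative and harmonic, with $c_h=1,0,0$, respectively. A bounded harmonic function is its own Poisson integral. Let $c=1$ if $f=H$, and $c=0$ otherwise. With $z'_s=w^{-1}(w(a)+is)$ we obtain
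\[
\frac{R(z'_s)}s=c+\frac1\pi\int_\R\frac{R(w^{-1}(\omega))}{(\omega-w(a))^2+s^2}\D\omega .
\]
As $s\downarrow0$ we have $|z_s'-a|=O(s^{1/p})$. Since $p<2$, the left side tends to $0$. By dominated convergence the right side tends to $c+\cJ_af(z)$.
\end{proof}

For $y\in Q$ put $\Psi_a(y)=\int(e^{-[j,y]}-1+[j,y])\,\nu_a(\mathrm dj)$.

\begin{lemma}\label{lem:Psi}
We have $|e^{-[a,y]}\Psi_a(y)|\le CH(y)$ for all $a\in\partial Q$ and $y\in Q$.
\end{lemma}

\begin{proof}
Since $\Psi_a(ry)=r^p\Psi_{ra}(y)$, we may assume $|y|=1$. The quantity to be bounded is $\cJ_af_y(a)$, where $f_y(z)=e^{-[z,y]}$. At the two endpoints of the segment $\{y\in Q:|y|=1\}$, the function $f_y$ is $e^{-\hat z}$ or its conjugate. So $\cJ_af_y(a)=0$ there, by Lemma~\ref{lem:harmonic}.

On the segment we have $|f_y(z)|=e^{-\cos(\theta/2)|z|}$. Hence $\nabla_yf_y$ and its first two derivatives in $z$ are bounded on $Q$. As $\int|j|\wedge|j|^2\,\nu_a(\mathrm dj)\le C$, the map $y\mapsto\cJ_af_y(a)$ is Lipschitz on the segment, uniformly in $a$. Its modulus is therefore at most $C(y_1\wedge y_2)\le CH(y)$.
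\end{proof}

\subsection{An identity for the intensity}

In the rest of this section $(X,L)$ is an $\eps$-system from $x$, with $\eps\in[0,1]$. We drop $\eps$ from $S$, $g$ and $\lambda$. For a bounded stopping time $\sigma$, the shifted pair is again an $\eps$-system, started from $X_\sigma$, and it is separated if $(X,L)$ is. All arguments below apply to it with $\E[\,\cdot\,|\cF_\sigma]$ in place of $\E$.

For every predictable real integrand $G(s,\xi)$,
\begin{equation}\label{eq:L1}
\E\sup_t\Big|\int_0^t\!\!\iint G\,j\D\tilde N\Big|\le CK^{1/p},\qquad\text{where }K=\E\iint|G|^p\D L .
\end{equation}
To see this, split the integral according to whether $|Gj|\le b$. By \eqref{eq:tail} and Doob's inequality, the two parts contribute at most $C(b^{2-p}K)^{1/2}$ and $Cb^{1-p}K$. Now take $b=K^{1/p}$.

Condition ii) of Definition~\ref{def:system} extends in the usual way to smooth time-dependent test functions that vanish at infinity together with their derivatives. Fix $t>0$ and $\xi\in G_\eps$. Then for $s<t$
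\begin{equation}\label{eq:green}
Z_s=Z^{t,\xi}_s:=S_{t-s}X_s(\xi)=S_tx(\xi)+\int_0^s\!\!\iint g_{t-r}(\xi-\zeta)\,j\,\tilde N(\mathrm dr,\mathrm d\zeta,\mathrm dj).
\end{equation}
This is a $Q$-valued local martingale. So it has an almost sure limit $Z_t$ as $s\uparrow t$.

\begin{proposition}\label{prop:key}
Let $t>0$ and $\xi\in G_\eps$.
\begin{enumerate}
\item The process
\[
\Pi(Z_s)+\frac1{p\sin\theta}\int_0^s\!\!\int g_{t-r}(\xi-\zeta)^2\,|a|^{2-p}\,L(\mathrm dr,\mathrm d\zeta),\qquad s<t,
\]
is a local martingale. In particular, $\Pi(Z)$ is a supermartingale.
\item For $s\le t$,
\begin{equation}\label{eq:key}
H(Z_s)=\E\Big[H(Z_t)+\int_s^t\!\!\int g_{t-r}(\xi-\zeta)^p\,L(\mathrm dr,\mathrm d\zeta)\,\Big|\,\cF_s\Big].
\end{equation}
Moreover, $\E e^{i\alpha w(Z_t)}=e^{i\alpha w(Z_0)}$ for all $\alpha\ge0$.
\item Almost surely, $X_t$ has the $\lambda$-density $X_t(\xi):=Z^{t,\xi}_t$.
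\end{enumerate}
\end{proposition}

Mixed moment estimates related to i) appear for $\varrho\le0$ in \cite{KM12,HO15}.

\begin{proof}
Part i) follows from integration by parts and \eqref{eq:tail}.

For ii), put $A_s=\int_0^s\!\int g_{t-r}(\xi-\zeta)^p\,L(\mathrm dr,\mathrm d\zeta)$ and $\tau_n=\inf\{s:|Z_s|\le1/n\}$. Abbreviate $g=g_{t-r}(\xi-\zeta)$. By Lemma~\ref{lem:nu}, the jumps of $Z$ that are produced at $(r,\zeta)$ have compensator $g^p\nu_{ga}\D L$. Moreover $Z_{r-}\in ga+Q$. It\^o's formula and Lemma~\ref{lem:harmonic} show that $H(Z)+A$, stopped at $\tau_n$, is a local martingale on $[0,t)$.

By i) we have $\PP(\sup_s\Pi(Z_s)>b)\le\Pi(Z_0)/b$. Since $p<2$, it follows from \eqref{eq:HPi} that $\sup_sH(Z_s)$ is integrable. We can thus remove the localization and let time tend to $t$, using dominated convergence for $H(Z)$ and monotone convergence for $A$. This gives \eqref{eq:key} for the processes stopped at $\tau_n$.

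If $\tau=\lim_n\tau_n<t$, then $Z_{\tau_n}\to0$, and the nonnegative supermartingale $Z$ vanishes on $[\tau,t)$. As $g>0$, the process $X$ has no jumps in $(\tau,t)$, so $L$ does not charge this interval. Letting $n\to\infty$ now proves \eqref{eq:key}. The same argument for the bounded harmonic function $e^{i\alpha w}$ gives the second claim.

For iii), note that $\E A_t\le H(Z_0)<\infty$. By \eqref{eq:L1}, $Z_s\to Z_t$ in $L^1(\PP)$. Since $\E|Z_s-Z_t|\le2|S_tx(\xi)|$, the convergence also holds in $L^1(\PP\otimes\lambda)$. On the other hand, the measures $S_{t-s}X_s$ converge vaguely to $X_{t-}$. Finally, $X_{t-}=X_t$ almost surely, because $L$ is continuous.
\end{proof}

\subsection{Bounds that are uniform in the mesh}

Put $k_\eps(r)=\int g_r^p\D\lambda$ and $\cH^\eps_r(x)=\int H(S_rx)\D\lambda$. By Lemma~\ref{lem:heat} and Minkowski's inequality,
\begin{equation}\label{eq:k}
k_\eps(r)\asymp(r+\eps^2)^{\kappa-1},\qquad\cH^\eps_r(x)\le Ck_\eps(r)\,m(x)^p .
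\end{equation}
Integrating \eqref{eq:key} over $\xi$ gives, for $s<t$,
\begin{equation}\label{eq:keyint}
\cH^\eps_{t-s}(X_s)=\E\Big[\int H(X_t(\xi))\,\lambda(\mathrm d\xi)+\int_s^tk_\eps(t-r)\D L_r\,\Big|\,\cF_s\Big].
\end{equation}

\begin{proposition}\label{prop:bounds}
Let $\sigma\le T$ be a stopping time, let $h>0$, and assume that $\delta=h\vee\eps^2<1$. Then
\begin{gather}
\E\,m(X_\sigma)\le m(x),\qquad\E V_\eps(X_\sigma)\le e^TV_\eps(x),\qquad\E L_\infty\le Cm(x)^p,\label{eq:growth}\\
\E[L_{\sigma+h}-L_\sigma]\le Ce^TV_\eps(x)\,(\log1/\delta)^{1-p}.\label{eq:modulus}
\end{gather}
If $0<\eps<1$, then
\begin{equation}\label{eq:smalla}
\E\int_0^T\!\!\int|a|^{2-p}\D L\le\frac{Ce^T\cE_\eps(x)}{\log1/\eps}.
\end{equation}
If $\kappa>0$ and the system is separated, then for all $\beta>0$ with $\beta\ge\eps^2$
\begin{equation}\label{eq:overlap}
\int_0^\infty\E\,\cH^0_\beta(X_s)\D s\le C\beta^\kappa m(x)^p .
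\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the growth bounds.} For $t>T$ we have $m(X_\sigma)=\int|Z^{t,\xi}_\sigma|\,\lambda(\mathrm d\xi)$. Also,
\[
e^{-\sigma}\cE_\eps(X_\sigma)=\int_\sigma^\infty e^{-t}\int\Pi(Z^{t,\xi}_\sigma)\,\lambda(\mathrm d\xi)\D t .
\]
Optional stopping for each $(t,\xi)$ gives the first two bounds in \eqref{eq:growth}. Since $\kappa<1$, we have $k_\eps(r-s)\ge ck_\eps(r)$ for $0\le s<r$. So \eqref{eq:keyint} for the shifted system yields
\begin{equation}\label{eq:Lcond}
\E[L_{\sigma+r}-L_\sigma]\le Ck_\eps(r)^{-1}\,\E\,\cH^\eps_r(X_\sigma),\qquad r>0 .
\end{equation}
Take $\sigma=0$, use \eqref{eq:k} and let $r\to\infty$ to obtain the third bound.

\emph{Step 2: the modulus of continuity.} Let $I(r)=\E\int\Pi(S_rX_\sigma)\D\lambda$. Then $\int_\delta^1I(r)\D r\le e^{T+1}V_\eps(x)$. Hence there is an $r\in(\delta,1)$ with $rI(r)\le Ce^TV_\eps(x)/\log(1/\delta)$. For this $r$ we have $k_\eps(r)^{-1}\le Cr^{d(p-1)/2}\le Cr^{p-1}$, because $d\ge2$. By \eqref{eq:HPi} and H\"older's inequality, the right side of \eqref{eq:Lcond} is at most $C(rI(r))^{p-1}m(x)^{2-p}$. Since $r>h$, this proves \eqref{eq:modulus}.

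\emph{Step 3: the mass at jumping sites.} The increasing process in Proposition~\ref{prop:key} i) has expectation at most $\Pi(S_tx(\xi))$. Integration against $e^{-t}\D t\,\lambda(\mathrm d\xi)$ gives
\[
\E\int_0^\infty\!\!\int e^{-s}|a|^{2-p}\,L(\mathrm ds,\mathrm d\zeta)\cdot\int_0^\infty e^{-r}\!\int g_r^2\D\lambda\D r\le C\cE_\eps(x).
\]
By Lemma~\ref{lem:heat}, the second factor is at least $c\int_0^1(r+\eps^2)^{-d/2}\D r\ge c\log(1/\eps)$. This proves \eqref{eq:smalla}.

\emph{Step 4: the overlap.} For a separated system, the first term on the right of \eqref{eq:keyint} vanishes for almost every $t$. Take $t=s+\beta$ and integrate over $s$:
\[
\int_0^\infty\E\,\cH^\eps_\beta(X_s)\D s\le\E L_\infty\int_0^\beta k_\eps(r)\D r\le C\beta^\kappa m(x)^p .
\]
For $\eps>0$, Lemma~\ref{lem:heat} ii) and the monotonicity in \eqref{eq:H} give $\cH^0_\beta\le C\cH^\eps_{c_0\beta}$. This proves \eqref{eq:overlap}.
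\end{proof}

\section{Existence and uniqueness of the continuum process}\label{sec:existence}

\subsection{Preliminaries: generalized Feller semigroups}\label{ssec:feller}

By Fatou's lemma $V$ is vaguely lower semicontinuous, and it dominates the mass. So the sets $K_R=\{V\le R\}$ are compact, and $(E,V)$ is a weighted space in the sense of \cite{DT10}. Let $\cB_V(E)$ be the closure of the bounded continuous complex functions on $E$ in the norm $\|f\|_V=\sup|f|/V$. By \cite[Theorem 2.7]{DT10}, a function $f$ belongs to $\cB_V(E)$ if and only if it is continuous on every $K_R$ and $\sup_{E\setminus K_R}|f|/V\to0$ as $R\to\infty$.

A \emph{generalized Feller semigroup} is a semigroup of positive bounded operators $P_t$ on $\cB_V(E)$ such that $P_0$ is the identity, $\|P_t\|$ is bounded near $t=0$, and $P_tf(x)\to f(x)$ as $t\downarrow0$ for all $f$ and $x$.

\begin{lemma}\label{lem:dense}
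The linear span $\cD$ of $\{F_y:y\in\cT\}$ is dense in $\cB_V(E)$.
\end{lemma}

\begin{proof}
The space $\cD$ is an algebra of bounded continuous functions that contains the constants and separates points. It is closed under conjugation, which exchanges the components of $y$. Let $f$ be real and continuous with $|f|\le1$. By the Stone--Weierstrass theorem there is a real $f'\in\cD$ with $|f-f'|\le1/R$ on $K_R$. Then $f''=(f'\wedge1)\vee(-1)$ satisfies $\|f-f''\|_V\le2/R$. Moreover, $f''$ is a uniform limit of polynomials in $f'$.
\end{proof}

\subsection{Limits of approximating systems}

\begin{proposition}\label{prop:tight}
Let $\eps_n\in[0,1)$ tend to $0$. Let $(X^n,L^n)$ be separated $\eps_n$-systems from $x_n$, where $x_n\to x$ vaguely and $\sup_nV_{\eps_n}(x_n)<\infty$. Then $x\in E$, and the sequence $(X^n,L^n)$ is tight in $D([0,\infty),\cM^2)\times C([0,\infty),\cM)$. Every limit point is a $0$-system from $x$, and it is separated if $\kappa>0$.
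\end{proposition}

\begin{proof}
Lemma~\ref{lem:heat} ii) and Fatou's lemma bound the part $r\le1$ of the integral $\cE_0(x)$. The remaining part is at most $Cm(x)^2$. Hence $x\in E$.

\emph{Step 1: tightness.} The first bound in \eqref{eq:growth}, applied to hitting times, gives $\PP(\sup_tm(X^n_t)>b)\le m(x_n)/b$. Let $\varphi\in C_c^\infty(\R^d)$, let $\sigma\le T$ be a stopping time and let $h<1$. By \eqref{eq:L1} and \eqref{eq:modulus},
\begin{equation}\label{eq:aldous}
\E\sup_{s\le h}|\langle X^n_{\sigma+s}-X^n_\sigma,\varphi\rangle|\le C'h+C'\big(\log1/(h\vee\eps_n^2)\big)^{-(p-1)/p}.
\end{equation}
The constant $C'$ depends also on $\varphi$, on $T$ and on the bound for the weights. By \eqref{eq:modulus}, \eqref{eq:aldous} and Aldous's criterion \cite{Ald78}, the processes $X^n$ and $L^n$ are tight after integration against test functions. This implies tightness of the measure-valued processes \cite[Theorem 16.27]{Kal02}.

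Let $(X,L)$ be the limit along a subsequence. Then $X$ has bounded mass, and $\E L_\infty<\infty$ by \eqref{eq:growth}. The process $L$ is continuous, being a Skorokhod limit of continuous processes.

\emph{Step 2: the martingale problem.} For $y\in\R^2$ put $\chi_a(y)=\int(e^{ij\cdot y}-1-ij\cdot y)\,\nu_a(\mathrm dj)$. For $y=(\varphi,\psi)\in C_c^\infty(\R^d,\R^2)$ write $\langle X,y\rangle=\langle u,\varphi\rangle+\langle v,\psi\rangle$. By It\^o's formula,
\begin{equation}\label{eq:char}
e^{i\langle X^n_t,y\rangle}-\int_0^te^{i\langle X^n_{s-},y\rangle}\Big(i\langle X^n_s,\cA_{\eps_n}y\rangle\D s+\int\chi_a(y(\xi))\,L^n(\mathrm ds,\mathrm d\xi)\Big)
\end{equation}
is a local martingale, and its jumps are bounded by $2$.

By Lemma~\ref{lem:nu}, $\chi_a(y(\xi))$ is bounded uniformly in $a$ and $\xi$, and it tends to $\chi_0(y(\xi))$ uniformly in $\xi$ as $a\to0$. By \eqref{eq:growth} and \eqref{eq:smalla}, replacing $\chi_a$ by $\chi_0$ thus changes \eqref{eq:char} by a term that tends to $0$ in probability, locally uniformly in time. Also $\cA_{\eps_n}y\to\cA_0y$ uniformly. Since $L$ is continuous, \eqref{eq:char} converges jointly with $(X^n,L^n)$ to the same expression formed with $X,L,\cA_0,\chi_0$. A limit of local martingales with uniformly bounded jumps is a local martingale \cite[Proposition IX.1.17]{JS03}, here in the filtration of $(X,L)$.

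These local martingales determine semimartingale characteristics \cite[Theorem II.2.42]{JS03}. So each vector $(\langle X,y_l\rangle)_{l\le k}$ is a special semimartingale with drift $(\langle X,\cA_0y_l\rangle)_{l\le k}$ and without continuous martingale part. Its jump compensator is the image of $\nu_0(\mathrm dj)L(\mathrm dt,\mathrm d\xi)$ under $(\xi,j)\mapsto(j\cdot y_l(\xi))_{l\le k}$. Let $(y_l)$ run through a countable family that generates the vague topology. It follows that the jump compensator of $X$ is the image of the same measure under $(\xi,j)\mapsto j\delta_\xi$. Hence $(X,L)$ is a $0$-system.

\emph{Step 3: separation.} Let $\kappa>0$. By \eqref{eq:H}, the functional $\cH^0_\beta$ is comparable to a vaguely lower semicontinuous one. So Fatou's lemma and \eqref{eq:overlap} give $\int_0^\infty\E\,\cH^0_\beta(X_s)\D s=O(\beta^\kappa)$. By \eqref{eq:keyint} for the limit,
\[
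\int_\beta^\infty\E\int H(X_t(\xi))\D\xi\D t=O(\beta^\kappa).
\]
Let $\beta\to0$. Since $H$ vanishes only on $\partial Q$, the system is separated.
\end{proof}

\begin{lemma}\label{lem:exist}
If $\kappa>0$, there is a separated $0$-system from every $x\in E$.
\end{lemma}

\begin{proof}
First let $x$ have bounded densities with compact support. On a site $k$ with even coordinate sum put only type $u$, with height twice the average of $u$ over $\eps k+[0,\eps)^d$. Do the same with $v$ on the other sites. The rescaled states converge vaguely to $x$ and have bounded weight $V_\eps$. Apply Proposition~\ref{prop:tight} to the lattice models \eqref{eq:rescaled}.

For general $x\in E$, let $x_n$ be the restriction of $S^0_{1/n}x$ to the ball of radius $n$. Then $x_n\to x$ and $V(x_n)\le eV(x)$. Apply Proposition~\ref{prop:tight} with $\eps_n=0$.
\end{proof}

\subsection{Approximation of the semigroup}

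In this subsection and the next we assume $\kappa>0$, and $S=S^0$. For each $y\in\cT$ fix one separated $0$-system $(Y,\bar L)$ from $y$. Write $T_\zeta f=f(\cdot-\zeta)$. For $h\in(0,\frac12]$ put $\beta=h^{(d+2)/\kappa}$ and
\[
U^h_{t,y}(x)=h^{-d-1}\int_t^{t+h}\!\!\int_{[0,h]^d}\E F(x,T_\zeta S_\beta Y_r)\D\zeta\D r .
\]
The function $S_\beta Y_r$ is continuous and vanishes at infinity. Hence $U^h_{t,y}$ is vaguely continuous on sets of bounded mass. As it is bounded by $1$, it belongs to $\cB_V(E)$.

The next proposition is the comparison of generators. Smoothing the self-duality by $S_\beta$ is a device from \cite{DFM03,BHO16}, and \eqref{eq:triangle} below is the argument of \cite[Lemma 4.4.10]{EK86}. The average over the shift $\zeta$ allows us to use nothing about the intensities except their total mass.

\begin{proposition}\label{prop:compare}
Let $y\in\cT$ and $R,T<\infty$. There is a constant $C'=C'(d,\varrho,y,R,T)$ with the following property. If $h\le\frac12$ and $0\le\eps^2\le\beta^{4+d/2}$, and if $(X,L)$ is a separated $\eps$-system from $x$ with $V_\eps(x)\le R$, then
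\begin{equation}\label{eq:compare}
\sup_{t\le T}\big|\E F(X_t,y)-U^h_{t,y}(x)\big|\le C'(\log1/h)^{-(p-1)/p}.
\end{equation}
\end{proposition}

\begin{proof}
Take $(Y,\bar L)$ independent of $(X,L)$, and set
\[
f_\zeta(s,r)=\E F(X_s,T_\zeta S_\beta Y_r)=\E F(Y_r,T_{-\zeta}S_\beta X_s).
\]

\emph{Step 1: the increments of $f_\zeta$.} Let $y'$ be a smooth $Q$-valued function that vanishes at infinity together with its derivatives. It\^o's formula gives
\begin{align*}
\E F(X_t,y')-F(x,y')={}&-\E\int_0^tF(X_s,y')\,[X_s,\cA_\eps y']\D s\\
&+\E\int_0^t\!\!\int F(X_{s-},y')\,\Psi_a(y'(\xi))\,L(\mathrm ds,\mathrm d\xi).
\end{align*}
Since $X_{s-}\ge a\delta_\xi$, we have $|F(X_{s-},y')|\le|e^{-[a,y'(\xi)]}|$. By Lemma~\ref{lem:Psi} the last integrand has modulus at most $CH(y'(\xi))$. Together with \eqref{eq:growth} this also shows that the local martingale in It\^o's formula is a martingale.

Apply the formula conditionally on $Y$ with $y'=T_\zeta S_\beta Y_r$. Apply its analogue for $Y$ conditionally on $X$ with $y'=T_{-\zeta}S_\beta X_s$. The two drift integrands differ only in that $\cA_\eps$ or $\cA_0$ acts on $S_\beta Y_r$. By Taylor's formula and independence, their expectations differ by at most $C\eps^2\beta^{-2-d/2}m(x)m(y)\le C'\beta^2$.

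\emph{Step 2: integration over a triangle.} For $t\le T+1$ put $\Gamma_\zeta(t)=\int_0^t(f_\zeta(s,0)-f_\zeta(0,s))\D s$. Then
\begin{equation}\label{eq:triangle}
\Gamma_\zeta(t)=\int_0^t\big(f_\zeta(t-r,r)-f_\zeta(0,r)\big)\D r-\int_0^t\big(f_\zeta(s,t-s)-f_\zeta(s,0)\big)\D s .
\end{equation}
Insert Step 1 into both integrals. Both drift terms are integrated over the triangle $\{s+r\le t\}$. Therefore
\begin{align*}
|\Gamma_\zeta(t)|\le C'\beta^2&+C\,\E\int_0^\infty\!\!\iint H(S_\beta Y_r(\xi-\zeta))\,L(\mathrm ds,\mathrm d\xi)\D r\\
&+C\,\E\int_0^\infty\!\!\iint H(S_\beta X_s(\xi+\zeta))\,\bar L(\mathrm dr,\mathrm d\xi)\D s .
\end{align*}
By independence, the integrals of the two expectations over $\zeta\in\R^d$ are
\[
\E L_\infty\int_0^\infty\E\,\cH^0_\beta(Y_r)\D r\qquad\text{and}\qquad\E\bar L_\infty\int_0^\infty\E\,\cH^0_\beta(X_s)\D s .
\]
Both are at most $C'\beta^\kappa=C'h^{d+2}$, by \eqref{eq:growth} and \eqref{eq:overlap}. Since $\beta\le h$, we obtain for $t\le T$
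\[
h^{-d-1}\int_{[0,h]^d}|\Gamma_\zeta(t+h)-\Gamma_\zeta(t)|\D\zeta\le C'h .
\]

\emph{Step 3: removal of the average.} By Step 2, $U^h_{t,y}(x)$ is within $C'h$ of the average of $f_\zeta(s,0)=\E F(X_s,T_\zeta S_\beta y)$ over $s\in[t,t+h]$ and $\zeta\in[0,h]^d$. The function $e^{-z}$ is $1$-Lipschitz on the right half-plane, and $\|T_\zeta S_\beta y-y\|_\infty\le C'h$. Hence
\[
|f_\zeta(s,0)-\E F(X_t,y)|\le C'h+\E\big|[X_s-X_t,y]\big| .
\]
The estimate \eqref{eq:aldous} holds for $X$ as well, and $\eps^2\le h$. This completes the proof.
\end{proof}

\begin{proposition}\label{prop:semigroup}
For every $x\in E$, the process $X$ has the same law in all separated $0$-systems from $x$. It is strong Markov, and $P_tf(x)=\E_xf(X_t)$ defines a generalized Feller semigroup with $\|P_t\|\le e^t$ that satisfies \eqref{eq:selfdual}. Moreover, if $X^\eps$ is a rescaled lattice model from $x$, where $\eps\le\frac12$ and $V_\eps(x)\vee V(x)\le R$, then
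\begin{equation}\label{eq:rate}
\sup_{t\le T}\big|\E F(X^\eps_t,y)-P_tF_y(x)\big|\le C'(\log1/\eps)^{-(p-1)/p},\qquad y\in\cT,
\end{equation}
with $C'=C'(d,\varrho,y,R,T)$.
\end{proposition}

\begin{proof}
By \eqref{eq:compare} with $\eps=0$, every separated $0$-system from $x$ satisfies
\[
\E F(X_t,y)=\lim_{h\to0}U^h_{t,y}(x).
\]
The right side does not depend on the system. By \eqref{eq:growth} we have $X_t\in E$ almost surely, and $|\E f(X_t)|\le e^t\|f\|_VV(x)$. By Lemmas~\ref{lem:dense} and~\ref{lem:exist}, $P_tf(x)$ is thus well defined for $f\in\cB_V(E)$ and $x\in E$, and $\|P_tf\|_V\le e^t\|f\|_V$.

The convergence $U^h_{t,y}\to P_tF_y$ is uniform on each $K_R$, and all these functions are bounded by $1$. So it holds in $\|\cdot\|_V$. Hence $P_t$ maps $\cD$, and then all of $\cB_V(E)$, into $\cB_V(E)$.

Let $\sigma$ be a bounded stopping time. Then $X_\sigma\in E$ almost surely. Apply Proposition~\ref{prop:compare} to the shifted system, conditionally on $\cF_\sigma$ and on the event $\{V(X_\sigma)\le R\}$. Letting $h\to0$ and then $R\to\infty$ gives
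\[
\E[f(X_{\sigma+t})\,|\,\cF_\sigma]=P_tf(X_\sigma)
\]
for $f\in\cD$, and by density for $f\in\cB_V(E)$. This yields the strong Markov property, the semigroup property and the uniqueness of the finite-dimensional distributions. Positivity is clear. By right-continuity of the paths, $P_tf(x)\to f(x)$ as $t\downarrow0$ for $f\in\cD$, and this extends by density.

For $x\in\cT$ we have $F(x,T_\zeta S_\beta Y_r)=F(Y_r,T_{-\zeta}S_\beta x)$. So Step 3 of the previous proof, applied to $Y$, gives $U^h_{t,y}(x)\to\E F(Y_t,x)$. This is \eqref{eq:selfdual}.

Finally, choose $h$ with $\eps^2=\beta^{4+d/2}$, so that $\log(1/h)\asymp\log(1/\eps)$. If $h\le\frac12$, apply \eqref{eq:compare} to $X^\eps$ and to $X$ to obtain \eqref{eq:rate}. Otherwise $\eps$ is bounded below, and \eqref{eq:rate} is trivial.
\end{proof}

\subsection{Explicit formulas}

Here $k_0(r)=k_*r^{\kappa-1}$, where $k_*=p^{-d/2}(2\pi)^{\kappa-1}$.

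\begin{proposition}\label{prop:explicit}
Let $\kappa>0$, let $(X,L)$ be a separated $0$-system from $x=(u_0,v_0)\in E$, and let $t>0$.
\begin{enumerate}
\item The mean intensity is
\[
\E L_t=\frac{\sin\pi\kappa}{\pi k_*}\int_0^t(t-s)^{-\kappa}\int H(S_sx(\xi))\D\xi\D s .
\]
\item For almost every $\xi$ we have $u_t(\xi)v_t(\xi)=0$ almost surely, and $u_t(\xi)^p-v_t(\xi)^p$ has the Cauchy distribution with location $\operatorname{Re}w(S_tx(\xi))$ and scale $H(S_tx(\xi))$.
\item For every $\varphi\in C_c(\R^d)$, with convergence in $L^1(\PP)$,
\[
\int_0^t\!\!\int\varphi\D L=\lim_{h\downarrow0}\frac\kappa{k_*h^\kappa}\int_0^t\!\!\int\varphi(\xi)\,H(S_hX_s(\xi))\D\xi\D s .
\]
\item If $u_0\ne0$ and $v_0\neq0$, then almost surely $L_t>0$, and the masses of the jumps in $(0,t]$ have infinite sum.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Lambda(t)=\E L_t$. By \eqref{eq:keyint},
\begin{equation}\label{eq:abel}
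\E\int H(X_t(\xi))\D\xi=\cH^0_t(x)-k_*\int_0^t(t-s)^{\kappa-1}\D\Lambda(s).
\end{equation}
The left side vanishes for almost every $t$. Convolution with $s^{-\kappa}$ gives i).

The function $s\mapsto\cH^0_s(x)$ is locally Lipschitz on $(0,\infty)$, because $|\nabla H(z)|\le C|z|^{p-1}$ and $s\mapsto S_sx$ is smooth in $L^p$. It is integrable at $0$ by \eqref{eq:k}. By i), $\Lambda$ is locally Lipschitz on $(0,\infty)$. So the right side of \eqref{eq:abel} is continuous, and it vanishes for every $t>0$. Thus $X_t(\xi)\in\partial Q$ almost surely for almost every $\xi$. The characteristic function in Proposition~\ref{prop:key} ii) now gives ii).

For iii) we use Meyer's method of approximate Laplacians \cite{Mey66}. Let $\varphi\ge0$, $A_t=\int_0^t\!\int\varphi\D L$ and $c_h=k_*h^\kappa/\kappa$. We have $(g^0_r)^p=k_0(r)g^0_{r/p}$. By \eqref{eq:key} and ii), the expression under the limit in iii) therefore differs from
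\[
A^h_t=\int_0^t\E\Big[c_h^{-1}\int_s^{s+h}k_0(s+h-r)\D A_r\,\Big|\,\cF_s\Big]\D s
\]
by at most $\E L_\infty\sup_{r\le h}\|S_r\varphi-\varphi\|_\infty$ in $L^1(\PP)$. The map $A\mapsto A^h$ is linear, and $\E A^h_\infty\le\E A_\infty$ for increasing $A$. So it suffices to prove $A^h_t\to A_t$ for continuous increasing adapted $A$ bounded by a constant $K$.

Let $D=A-A^h$ and $W_s=\E[D_\infty-D_s|\cF_s]$. Then
\[
0\le W_s\le\E\big[\sup\nolimits_r(A_{r+h}-A_r)\,\big|\,\cF_s\big].
\]
By Doob's inequality, $\sup_sW_s\to0$ in $L^2$ as $h\to0$. Since $\E[A^h_\infty-A^h_s|\cF_s]\le K$, we have $\E(A^h_\infty)^2\le2K^2$. Hence $\E D_\infty^2=2\E\int_0^\infty W\D D\to0$, and so $D_t=\E[D_\infty|\cF_t]-W_t\to0$ in $L^2$.

On $\{L_t=0\}$, formula \eqref{eq:green} gives $X_s=S_sx$ for $s<t$. Under the hypothesis of iv) this contradicts separation. The claim on the jumps then follows from $\int(|j|\wedge1)\,\nu_0(\mathrm dj)=\infty$.
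\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ssec:proof}

Let $\kappa>0$. Existence is Lemma~\ref{lem:exist}, and the assertions of i) about $X$ are in Proposition~\ref{prop:semigroup}. By Proposition~\ref{prop:explicit} iii), $L$ is a functional of $X$. So the law of the pair is unique.

Let $\kappa\le0$, let $(X,L)$ be a $0$-system from $x$, and let $0<t_1<t_2$. Take $s=0$ in \eqref{eq:keyint} and integrate over $t\in[t_1,t_2+1]$. This gives
\[
\E[L_{t_2}-L_{t_1}]\int_0^1k_0(r)\D r\le\int_{t_1}^{t_2+1}\cH^0_t(x)\D t<\infty .
\]
By \eqref{eq:k} the integral on the left diverges. Hence $L=0$, and $X_t=S^0_tx$ by \eqref{eq:green} and Proposition~\ref{prop:key} iii). If both components of $x$ are nonzero, then both densities are strictly positive. This proves ii).

In the situation of iii), Proposition~\ref{prop:tight} gives $x\in E$ and tightness. Every limit point is a $0$-system from $x$, and it is separated if $\kappa>0$. By i) and ii) there is only one limit point. \qed

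\section{Conclusions and Outlook}\label{sec:outlook}

For $d\ge2$ and $0<\varrho<1$, Theorem~\ref{thm:main} decides when the infinite rate lattice model has a random diffusive limit, the critical correlation included. It also describes that limit by a well-posed jump equation. Three questions are not covered.

\subsubsection*{On finite branching rates}
We send $\gamma$ to infinity before rescaling. Identity \eqref{eq:key} uses the exact form of the measures $\nu_a$, so our proof says nothing about the rescaled solutions of \eqref{eq:sbm} for fixed $\gamma$.

\subsubsection*{On infinite mass}
Constant initial states and complementary half-spaces would require spatial weights in $V$. We have not carried out this extension.

\subsubsection*{On nonpositive correlations}
For $\varrho\le0$ we have $p\ge2$. Then $\nu_0$ is not a L\'evy measure, and \eqref{eq:spde} has no meaning.

\appendix
\section{Heat kernel estimates}\label{app}

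\begin{lemma}\label{lem:heat}
Let $\eps\in[0,1]$ and $r>0$.
\begin{enumerate}
\item For $q\in\{p,2\}$ we have $\int(g^\eps_r)^q\D\lambda_\eps\asymp(r+\eps^2)^{-d(q-1)/2}$.
\item There is a constant $c_0\ge1$ such that $g^0_r(\xi')\le Cg^\eps_{c_0r}(\xi)$ whenever $0<\eps^2\le r$, $\xi\in G_\eps$ and $\xi'\in\xi+[0,\eps)^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\eps>0$ we have $g^\eps_r(\eps k)=\eps^{-d}\prod_i\pi_{r/\eps^2}(k_i)$, where $\pi_t$ is the kernel of the simple random walk on $\Z$ with jump rate one. The standard Gaussian estimates \cite{Del99} give $\pi_t\le C(1+t)^{-1/2}$, and
\[
\pi_t(n)\ge ct^{-1/2}e^{-Cn^2/t}\qquad\text{for }t\ge1,\ |n|\le t .
\]
The lower bound extends to $|n|>t\ge1$, because there $\pi_t(n)\ge e^{-t}(t/2)^{|n|}/|n|!\ge e^{-3n^2/t}$. In the situation of ii) we have $g^0_r(\xi')\le Cr^{-d/2}e^{-\|\xi\|^2/(4r)}$, with $\|\cdot\|$ the Euclidean norm. This proves ii).

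The upper bound in i) follows from $g^\eps_r\le C(r+\eps^2)^{-d/2}$. By Chebyshev's inequality, half of the mass of $g^\eps_r$ lies in a ball of $\lambda_\eps$-measure at most $C(r+\eps^2)^{d/2}$. H\"older's inequality then gives the lower bound.
\end{proof}

\end{document}
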